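\documentclass[11pt]{amsart}
\usepackage{amsmath,amsfonts,amsthm,amssymb}
\usepackage{enumerate}
\usepackage{hyperref}

\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\T}{{\mathbb T}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\F}{{\mathbb F}}
\newcommand{\tM}{\widetilde M}
\newcommand{\tL}{\widetilde\Lambda}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cD}{\mathcal D}
\newcommand{\ind}{\operatorname{ind}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\ev}{\operatorname{ev}}
\renewcommand{\phi}{\varphi}

\begin{document}

\title[Closed geodesics and the homology of the universal cover]{On the closed geodesics of a manifold\\ whose universal cover has infinite homology}
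\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
Let $M$ be a closed manifold whose universal cover has infinite-dimensional homology over some field. We prove that every Finsler metric on $M$ has infinitely many contractible closed geodesics, which can be chosen with the same Morse index and with diverging lengths. This solves the closed geodesic problem whenever the fundamental group $\Gamma$ satisfies $\dim H^*(\Gamma;K\Gamma)\neq1$ for some field $K$. Combined with known results, it also solves the problem for all Riemannian four-manifolds that are not aspherical.
\end{abstract}

\maketitle

\section{Introduction}

Let $M$ be a closed connected manifold of dimension $n\geq2$ and let $F$ be a Finsler metric on it, for instance a Riemannian one. We write $\tM$ for the universal cover of $M$ and $\Gamma$ for the group of deck transformations. The \emph{closed geodesics} of $F$ are the non-constant critical points of the energy
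\[
E(\gamma)=\int_0^1F(\gamma,\dot\gamma)^2\,dt,\qquad \gamma\in H^1(\T,M),\quad \T=\R/\Z,
\]
and we denote by $\ind(c)$ the Morse index of a closed geodesic $c$. Together with $c$, all the iterates $c^m(t):=c(mt)$ are critical points. For this reason one counts closed geodesics with different images, which are called \emph{geometrically distinct}.

The \emph{closed geodesic problem} asks whether there are always infinitely many of them. For Riemannian metrics and finite $\Gamma$ the answer is now known to be positive. Building on \cite{GM69,VS76,Fra92,Ban93} and on the recent solution for spheres \cite{OAI26}, this was proved by Wang \cite{Wan26} and by Chen, Deng and Zhang \cite{CDZ26}. For Finsler metrics there are the counterexamples of Katok \cite{Kat73}. Duan and Xie \cite{DX26} showed that every counterexample with finite $\Gamma$ is covered by a manifold with the integral cohomology of a compact rank-one symmetric space, and they asked whether $\Gamma$ has to be finite.

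Indeed, for infinite $\Gamma$ the problem is open. Minimizing the length in free homotopy classes solves it, unless $\Gamma$ is covered by the conjugates of finitely many cyclic subgroups. The case $\Gamma=\Z$ is due to Bangert and Hingston \cite{BH84}, see \cite{BJ11} for Finsler metrics, and together with \cite{BCEL25} it settles all infinite residually finite groups. There are further results for certain connected sums \cite{RT22}, under assumptions on the action of $\Gamma$ on the higher homotopy groups \cite{SZ23}, and for generic metrics when $b_1(M)>0$ \cite{CM24}. Less is known about \emph{contractible} closed geodesics. There are infinitely many of them if the word problem in $\Gamma$ is unsolvable \cite{Gro00}, and they grow exponentially for bumpy metrics on certain connected sums \cite{PP05}.

Here we look for contractible closed geodesics under an assumption that involves only the universal cover.

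\begin{definition}
We say that $\tM$ is \emph{homologically infinite} if there is a field $K$, of any characteristic, such that $\dim_KH_*(\tM;K)=\infty$.
\end{definition}

Our main result reads as follows.

\begin{theorem}\label{thm:main}
Let $(M,F)$ be a closed connected Finsler $n$-manifold such that $\tM$ is homologically infinite. Then $F$ has infinitely many geometrically distinct contractible closed geodesics. More precisely, among any $4n$ consecutive sufficiently large integers there is an integer $j$ for which there exists a sequence of geometrically distinct contractible closed geodesics with Morse index $j$ and with lengths tending to infinity.
\end{theorem}

For most groups the hypothesis holds automatically. Recall that, among the groups of type $FP$ over a field $K$, the Poincar\'e duality groups are those for which the total dimension of $H^*(\Gamma;K\Gamma)$ is one.

\begin{corollary}\label{cor:group}
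If $\dim_KH^*(\Gamma;K\Gamma)\neq1$ for some field $K$, then the conclusion of Theorem \ref{thm:main} holds for every closed Finsler manifold with fundamental group $\Gamma$.
\end{corollary}

In dimension at most three every closed Riemannian manifold other than the circle has infinitely many closed geodesics, see \cite{OAI26}. In the next dimension only aspherical manifolds are left.

\begin{corollary}\label{cor:four}
Let $M$ be a closed connected four-manifold which is not aspherical. Then every Riemannian metric on $M$ has infinitely many geometrically distinct closed geodesics. If $\Gamma$ is infinite, the same is true for every Finsler metric.
\end{corollary}

\begin{remark}
Corollary \ref{cor:group} applies to all groups with infinitely many ends, to $SL_m(\Z)$ for $m\geq2$, to Higman's group and to Thompson's group $F$. Theorem \ref{thm:main} also applies to every connected sum $M_1\#M_2$ of dimension at least three such that $\pi_1(M_1)$ is infinite and $M_2$ is not a homotopy sphere. In general we assume nothing about conjugacy classes, finite quotients or torsion of $\Gamma$.
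\end{remark}

\begin{remark}
The hypothesis of Theorem \ref{thm:main} cannot be dropped. On the product of a round sphere of dimension at least two with a flat torus, the contractible closed geodesics are iterated great circles, so that the index bounds the length. We do not solve the closed geodesic problem in full. Our method says nothing when $\tM$ has finite-dimensional homology over every field, and in particular when $M$ is aspherical.
\end{remark}

The proof of Theorem \ref{thm:main} is by contradiction. If the index bounds the length, Morse theory builds the space $\Lambda$ of contractible loops with finitely many cells in the relevant dimensions. We show that this forces the homology of $\tM$ to be finite-dimensional. The main obstacle is that we cannot count, as one does in the theorem of Gromoll and Meyer \cite{GM69}. The loop space of $\tM$ has infinite Betti numbers, but each cell of $\Lambda$ has infinitely many lifts, and an infinite-dimensional $K\Gamma$-module and all its tensor powers may well be finitely generated.

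We use products instead. The cohomology of $\tM$ transgresses to the loop space, and infinitely many independent classes of the same degree give non-zero products of every length. On the other hand, finiteness of the cell structure implies that a ``compactly supported'' class is annihilated by all the transgressed classes in a subspace of finite codimension. It remains to pass from compactly supported classes to the unit, and this takes only $n+1$ steps because $M$ has dimension $n$. When the transgressed classes are nilpotent, which is always the case in positive characteristic, the steps are given by the powers of the Berstein class \cite{Ber76}. In the remaining case we localize the polynomial de Rham complex at generic transgressed classes.

The idea of bounding a dimension by means of cohomology functors that commute with direct sums goes back to Kropholler's work on groups of type $FP_\infty$ \cite{Kro93}. Long products of independent classes in loop space cohomology also appear, for a different purpose, in \cite{DX26}.

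\noindent The paper is organized as follows:

\begin{itemize}
\item Section \ref{s:morse} turns a bound on the length into a finiteness property of $\Lambda$.
\item Section \ref{s:trans} introduces the transgressed classes and proves the support lemma.
\item Section \ref{s:nil} treats the case in which these classes are nilpotent.
\item Section \ref{s:loc} treats classes of even degree in characteristic zero.
\item Section \ref{s:proof} contains the proofs of the results stated above.
\end{itemize}

\section{Escaping indices and finite degrees}\label{s:morse}

This section contains all the geometry that we need. Let $\Lambda\subset H^1(\T,M)$ be the component of contractible loops and set $\tL:=H^1(\T,\tM)$. The projection $\tL\to\Lambda$ is a regular covering with group $\Gamma$. Hence every left $\Z\Gamma$-module $V$ defines a local system on $\Lambda$, and $H^*(\Lambda;V)$ is the cohomology of the $\Gamma$-equivariant singular cochains on $\tL$ with values in $V$. Tensor products of modules carry the diagonal action.

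\begin{definition}
An integer $j$ is an \emph{escaping index} if there are contractible closed geodesics of Morse index $j$ and of arbitrarily large length. An integer $i$ is a \emph{finite degree} if the functor $V\mapsto H^i(\Lambda;V)$ commutes with direct sums.
\end{definition}

\begin{lemma}\label{l:distinct}
If $j\geq1$ is an escaping index, there is a sequence of geometrically distinct contractible closed geodesics of index $j$ whose lengths tend to infinity.
\end{lemma}

\begin{proof}
By Bott's iteration formula \cite{Bot56}, see \cite{Rad92} for Finsler metrics, for every closed geodesic $c$ either $\ind(c^m)=0$ for all $m$, or $\ind(c^m)\to\infty$. Up to time shifts, the closed geodesics with a given image are the iterates of at most two prime ones. So those among them that have index $j$ have bounded length.
\end{proof}

\begin{lemma}\label{l:finite}
If none of the integers $i-2n+1,\dots,i+1$ is an escaping index, then $i$ is a finite degree.
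\end{lemma}

\begin{proof}
Set $\Lambda^b:=\Lambda\cap\{E\leq b\}$. We recall the usual finite-dimensional approximation, see \cite{Rad92}. For $m$ large, $\Lambda^b$ retracts by an energy non-increasing deformation onto its subset of geodesic $m$-gons. This is a compact subset of $M^m$, near which the energy is the function $m\sum_k\operatorname{dist}(x_k,x_{k+1})^2$. This function is $C^1$, and it is smooth where consecutive vertices are distinct. Its critical points of positive energy correspond to closed geodesics, with the same index and nullity. The nullity is at most $2n-1$. By Sard's theorem the regular values are dense, and if $b>0$ is regular, then $\Lambda^b$ has the homotopy type of a finite complex.

By assumption there is a regular value $a>0$ such that no contractible closed geodesic with energy at least $a$ has index in $[i-2n+1,i+1]$. Let $a\leq b<b'$ be regular values. In the approximation, the critical set between the levels $b$ and $b'$ is compact and the energy is smooth near it. After a $C^2$-small perturbation supported there, all the critical points between these levels are non-degenerate. Since the eigenvalues of the Hessian vary continuously, each of them has index in $[\ind(c),\ind(c)+2n-1]$ for some contractible closed geodesic $c$ with $E(c)>b$. This index is therefore neither $i$ nor $i+1$, and for every $V$ we get
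\[
H^i(\Lambda^{b'},\Lambda^b;V)=H^{i+1}(\Lambda^{b'},\Lambda^b;V)=0 .
\]
Thus the restriction from $\Lambda^{b'}$ to $\Lambda^b$ is bijective in degree $i$ and surjective in degree $i-1$. Milnor's exact sequence gives $H^i(\Lambda;V)\cong H^i(\Lambda^a;V)$, naturally in $V$. The cohomology of a finite complex commutes with direct sums of local systems.
\end{proof}

If the $4n$ integers $j,\dots,j+4n-1$ are not escaping, then by Lemma \ref{l:finite} the $2n$ integers starting from $j+2n-1$ are finite degrees. This leads us to the following condition.

\medskip
\noindent\textbf{(F)}\quad There are arbitrarily large $i$ such that $i,\dots,i+2n-1$ are all finite degrees.
\medskip

To prove Theorem \ref{thm:main} it will be enough to establish the next statement, which is purely topological and occupies the following three sections.

\begin{proposition}\label{p:main}
If \emph{\textbf{(F)}} holds, then $H_*(\tM;K)$ is finite-dimensional for every field $K$.
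\end{proposition}

\section{The transgressed classes}\label{s:trans}

The dimension of $H_*(\tM;K)$ depends only on the characteristic of $K$. In Sections \ref{s:trans}--\ref{s:loc} we therefore fix $K=\F_p$ or $K=\Q$, and we assume that \textbf{(F)} holds and that $H_*(\tM;K)$ is infinite-dimensional. Our goal is a contradiction. Unadorned tensor products are taken over $K$.

Let $d$ be the smallest degree in which $H_d(\tM;K)$ is infinite-dimensional, and put $q:=d-1$. Since $\tM$ is a simply connected $n$-manifold, we have $1\leq q<n$. Hence \textbf{(F)} has the following consequence.

\medskip
\noindent\textbf{(F$'$)}\quad Every residue class modulo $q$ contains arbitrarily large integers $a$ such that both $a$ and $a+q$ are finite degrees.
\medskip

Triangulate $M$ and let $C=C_*(\tM;K)$ be the simplicial chain complex of the lifted triangulation. It is a bounded complex of finitely generated free $K\Gamma$-modules. The module
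\[
H:=C_d/\partial C_{d+1}
\]
has countable dimension and contains $H_d(\tM;K)$. The projection $C_d\to H$ is an equivariant cocycle, which defines a class $z\in H^d(M;H)$. The evaluation map $\ev:\T\times\tL\to\tM$ is $\Gamma$-equivariant, so we can define the \emph{transgression} $\tau(\cdot):=\ev^*(\cdot)/[\T]$ with any coefficients. We set
\[
\iota:=\tau(z)\in H^q(\Lambda;H).
\]
Let $L$ be a field containing $K$ and let $\phi:H\to L$ be $K$-linear. Composing cocycles with $\phi$, we obtain ordinary classes
\[
z_\phi\in H^d(\tM;L),\qquad \iota_\phi=\tau(z_\phi)\in H^q(\tL;L).
\]
By construction $\langle z_\phi,x\rangle=\phi(x)$ for all $x\in H_d(\tM;K)$.

Let $\Omega\subset\tL$ be the space of loops based at a fixed point of $\tM$. Up to sign, the restriction of $\iota_\phi$ to $\Omega$ is the cohomology suspension of $z_\phi$. Hence it is primitive, that is, the concatenation map $\mu:\Omega^r\to\Omega$ satisfies
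\begin{equation}\label{e:prim}
\mu^*\iota_\phi=\operatorname{pr}_1^*\iota_\phi+\dots+\operatorname{pr}_r^*\iota_\phi .
\end{equation}
Moreover, $\langle\iota_\phi,y\rangle=\pm\phi(\sigma y)$ for $y\in H_q(\Omega;K)$, where $\sigma:H_q(\Omega;K)\to H_d(\tM;K)$ is the homology suspension.

\begin{lemma}\label{l:products}
For every $r\geq1$ there are $\phi_1,\dots,\phi_r:H\to K$ with $\iota_{\phi_1}\cdots\iota_{\phi_r}\neq0$.
\end{lemma}

\begin{proof}
Consider the Serre spectral sequence of the path fibration of $\tM$. As $H_s(\tM;K)$ is finite-dimensional for $s<d$, an induction shows that $H_t(\Omega;K)$ is finite-dimensional for $t<q$. The differentials of length $s<d$ that leave $E_{d,0}$ take values in subquotients of $H_{d-s}(\tM;K)\otimes H_{s-1}(\Omega;K)$, and these spaces are finite-dimensional. Therefore $E^d_{d,0}$, which is the image of $\sigma$, has finite codimension in $H_d(\tM;K)$.

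We can thus choose $y_1,\dots,y_r\in H_q(\Omega;K)$ such that the classes $\sigma y_l$ are linearly independent, and functionals with $\phi_k(\sigma y_l)=\delta_{kl}$. We expand $\mu^*(\iota_{\phi_1}\cdots\iota_{\phi_r})$ by \eqref{e:prim} and evaluate it on $y_1\times\dots\times y_r$. Since $q>0$, a term can contribute only if it contains exactly one class from each factor of $\Omega^r$. By the choice of the $\phi_k$ exactly one such term is non-zero, and the result is $\pm1$.
\end{proof}

\begin{lemma}\label{l:nilp}
If $K=\F_p$, or if $K=\Q$ and $q$ is odd, then $\iota_\phi$ is nilpotent for every $\phi:H\to K$.
\end{lemma}

\begin{proof}
If $q$ is odd and $K\neq\F_2$, then $\iota_\phi^2=0$. Otherwise $K=\F_p$, and $q$ is even or $p=2$. In this case $\iota_\phi^{p^s}=\mathcal S(\iota_\phi)$, where $\mathcal S$ is a composition of $s$ Steenrod powers, or of $s$ Steenrod squares if $p=2$. These operations commute with $\tau$, by the Cartan formula on $\T\times\tL$. Hence $\iota_\phi^{p^s}=\tau(\mathcal Sz_\phi)$. The class $\mathcal Sz_\phi$ lies in $H^{p^sq+1}(\tM;K)$, which vanishes for large $s$.
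\end{proof}

We now introduce the classes that play the role of compactly supported ones. We call a cochain on $\tL$ \emph{sparse} if, for each singular simplex, it vanishes on all but finitely many $\Gamma$-translates of that simplex. For a $K$-vector space $W$, let $P^*(W)$ be the cohomology of the complex of sparse $W$-valued cochains. The cup product of a sparse cochain with any cochain is sparse. In particular, $P^*(L)$ is a module over the ring $H^*(\tL;L)$.

Suppose that $\Gamma$ acts linearly on $W$. An equivariant cochain $c$ with values in $K\Gamma\otimes W$ can be written uniquely as
\[
c(\,\cdot\,)=\sum_{g\in\Gamma}g\otimes g\,c_1(g^{-1}\,\cdot\,),
\]
where $c_1$ is a sparse $W$-valued cochain. This gives an isomorphism
\begin{equation}\label{e:shapiro}
H^*(\Lambda;K\Gamma\otimes W)\cong P^*(W),
\end{equation}
which is compatible with the cup product by equivariant classes. The right-hand side does not depend on the action on $W$. Applying \eqref{e:shapiro} to trivial actions, we see that for all vector spaces $W,W'$ the natural map
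\begin{equation}\label{e:sum}
P^i(W)\otimes W'\longrightarrow P^i(W\otimes W')
\end{equation}
is an isomorphism whenever $i$ is a finite degree.

\begin{lemma}[Support lemma]\label{l:support}
Let $\xi\in P^a(L)$ and assume that $a+q$ is a finite degree. Then there is a finite-dimensional subspace $U\subset H$ such that $\xi\,\iota_\phi=0$ for every $K$-linear map $\phi:H\to L$ that vanishes on $U$.
\end{lemma}

\begin{proof}
By \eqref{e:sum}, the product $\xi\,\iota\in P^{a+q}(L\otimes H)$ is a finite sum $\sum_k\xi_k\otimes h_k$, with $\xi_k\in P^{a+q}(L)$ and $h_k\in H$. Then $\xi\,\iota_\phi=\sum_k\phi(h_k)\xi_k$, and we take for $U$ the span of the $h_k$.
\end{proof}

\section{The Berstein class and the nilpotent case}\label{s:nil}

In this section $L=K$. We show that nilpotence of the individual classes $\iota_\phi$ becomes uniform, thanks to \textbf{(F)}.

Let $I$ be the kernel of the augmentation $\varepsilon:K\Gamma\to K$. The \emph{Berstein class} $\beta\in H^1(\Lambda;I)$ is the image of $1\in H^0(\Lambda;K)$ under the connecting homomorphism of $0\to I\to K\Gamma\to K\to0$. It is the pull-back, under evaluation at time zero, of the class on $M$ defined in the same way. Since $\dim M=n$,
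\begin{equation}\label{e:beta}
\beta^{n+1}=0\quad\text{in }H^{n+1}(\Lambda;I^{\otimes(n+1)}).
\end{equation}
For every $K\Gamma$-module $W$, the connecting homomorphism of
\begin{equation}\label{e:ses}
0\longrightarrow I\otimes W\longrightarrow K\Gamma\otimes W\longrightarrow W\longrightarrow0
\end{equation}
is the cup product with $\beta$.

\begin{proposition}\label{p:nil}
If $\iota_\phi$ is nilpotent for every $\phi:H\to K$, then there is $r\geq1$ such that $\iota^r=0$ in $H^{rq}(\Lambda;H^{\otimes r})$. In particular, $\iota_{\phi_1}\cdots\iota_{\phi_r}=0$ for all $\phi_1,\dots,\phi_r:H\to K$.
\end{proposition}

\begin{proof}
The proof has two steps.
\medskip

\textbf{Step 1.} Let $\xi\in P^a(K)$, where $a+q$ is a finite degree. We claim that, if $t$ is large enough, then
\begin{equation}\label{e:kill}
\xi\,\iota_{\phi_1}\cdots\iota_{\phi_t}=0,\qquad\forall\,\phi_1,\dots,\phi_t:H\to K .
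\end{equation}
Let $U$ be given by Lemma \ref{l:support}. Choose functionals $\psi_1,\dots,\psi_u$ on $H$ whose restrictions to $U$ form a basis of the dual of $U$, and choose $s$ with $\iota_{\psi_l}^s=0$ for all $l$. Each $\phi_k$ is the sum of a linear combination of the $\psi_l$ and of a functional $\phi_k'$ that vanishes on $U$. Expand the product in \eqref{e:kill} accordingly. The ring $H^*(\tL;K)$ is graded commutative and $\xi\,\iota_{\phi_k'}=0$, so all the terms that contain some $\iota_{\phi_k'}$ vanish. The other terms are multiples of monomials of length $t$ in the $\iota_{\psi_l}$, and they vanish for $t>u(s-1)$.
\medskip

\textbf{Step 2.} We prove, by descending induction on $e=n+1,\dots,0$, that $\beta^e\iota^r=0$ for all large $r$. For $e=n+1$ this is \eqref{e:beta}. Assume it for $e+1$. By \textbf{(F$'$)} we can pick $r$ such that $\beta^{e+1}\iota^r=0$ and such that $a:=e+rq$ and $a+q$ are finite degrees. Put
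\[
W:=I^{\otimes e}\otimes H^{\otimes r},\qquad \eta:=\beta^e\iota^r\in H^a(\Lambda;W).
\]
Since $\beta\eta=0$, the long exact sequence of \eqref{e:ses} shows that $\eta$ is the image of a class $\widetilde\eta\in H^a(\Lambda;K\Gamma\otimes W)$. By \eqref{e:shapiro} and \eqref{e:sum}, $\widetilde\eta$ is a finite sum
\[
\widetilde\eta=\sum_k\xi_k\otimes w_k,\qquad \xi_k\in P^a(K),\quad w_k\in W .
\]
Using \textbf{(F$'$)} again, choose $t$ such that \eqref{e:kill} holds for each $\xi_k$ and such that $a+tq$ is a finite degree. Then
\[
\widetilde\eta\,\iota^t\in H^{a+tq}(\Lambda;K\Gamma\otimes W\otimes H^{\otimes t})\cong P^{a+tq}(K)\otimes W\otimes H^{\otimes t}.
\]
The contraction of this element with $\phi_1\otimes\dots\otimes\phi_t$ equals
\[
\sum_k(\xi_k\,\iota_{\phi_1}\cdots\iota_{\phi_t})\otimes w_k=0 .
\]
Decomposable functionals separate the points of an algebraic tensor product, so $\widetilde\eta\,\iota^t=0$. Applying the augmentation we get $\beta^e\iota^{r+t}=\eta\,\iota^t=0$, which completes the induction.

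The case $e=0$ is the first assertion. The second one follows by composing a cocycle representing $\iota^r$ with $\phi_1\otimes\dots\otimes\phi_r$.
\end{proof}

By Lemma \ref{l:nilp}, Proposition \ref{p:nil} contradicts Lemma \ref{l:products}, unless $K=\Q$ and $q$ is even.

\section{Localization at generic classes}\label{s:loc}

We are left with the case in which $K=\Q$ and $q$ is even. Now the classes $\iota_\phi$ need not be nilpotent, and we invert them instead. We take $L=\R$.

For $r\geq1$, let $\Phi_r$ be the set of $\Q$-linear maps $\phi:H\to\R$ with $\dim_\Q\ker\phi<r$, and let $\Phi_\infty:=\bigcup_r\Phi_r$. These sets are $\Gamma$-invariant. Since $H$ has countable dimension, every quotient of $H$ embeds $\Q$-linearly in $\R$. Hence every finite-dimensional subspace of $H$ is the kernel of an element of $\Phi_\infty$.

We need a strictly commutative model for cochains. For a space $X$, let $\cA(X)$ be Sullivan's algebra of real polynomial forms on the singular simplices of $X$. We use the polynomial de Rham theorem with local coefficients \cite{Sul77,Hal83}. It states that, if $X\to X/\Gamma$ is a regular covering and $V$ is a $\Q\Gamma$-module, then the equivariant $V$-valued polynomial forms on $X$ compute $H^*(X/\Gamma;V)$, naturally in $X$ and $V$ and compatibly with products. Let $\cA_s(X)\subset\cA(X)$ be the ideal of \emph{sparse} forms, defined as for cochains. As in \eqref{e:shapiro}, its cohomology is $H^*(X/\Gamma;\R\Gamma)$. In particular, $H^*(\cA_s(\tL))=P^*(\R)$.

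Represent $\iota$ by a closed equivariant $H$-valued polynomial form $\omega$ on $\tL$. The forms $\omega_\phi:=\phi\circ\omega\in\cA(\tL)$ are closed and of even degree, and $\Gamma$ permutes them by the rule $g\cdot\omega_\phi=\omega_{\phi\circ g^{-1}}$. If $\cB$ is a differential graded $\cA(\tL)$-module and $r\leq\infty$, we denote by $\cB_r$ the complex obtained by inverting the commuting operators $\omega_\phi$, $\phi\in\Phi_r$. Localization is exact, so $H^*(\cB_r)$ is obtained from $H^*(\cB)$ by inverting the classes $\iota_\phi$, $\phi\in\Phi_r$. Moreover, $\cB_\infty=\varinjlim\cB_r$. A compatible $\Gamma$-action on $\cB$ extends to each $\cB_r$, because $\Phi_r$ is invariant.

Finally, we regard $C=C_*(\tM;\Q)$ as a cochain complex in degrees $-n,\dots,0$, with augmentation $\varepsilon:C\to\Q$. For a complex $\cB$ of $\Q\Gamma$-modules we write $\cB\otimes_\Gamma C$ for the coinvariants of $\cB\otimes C$. This functor commutes with direct limits, and it preserves quasi-isomorphisms since $C$ is bounded and free. There is a chain map
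\[
N:\cA_s(X)\otimes_\Gamma C\longrightarrow\cA(X/\Gamma),\qquad N(\xi\otimes c):=\varepsilon(c)\sum_{g\in\Gamma}g\cdot\xi,
\]
which is natural in $X$.

\begin{proposition}\label{p:loc}
The case in which $K=\Q$ and $q$ is even cannot occur.
\end{proposition}

\begin{proof}
We argue in four steps.
\medskip

\textbf{Step 1.} We claim that $\cA_s(\tL)_\infty$ is acyclic. Let $\xi\in P^a(\R)$ and fix any $\psi\in\Phi_\infty$. By \textbf{(F$'$)} there is $t\geq0$ such that $a+tq+q$ is a finite degree. Apply Lemma \ref{l:support} to $\xi\,\iota_\psi^t$, and let $\phi\in\Phi_\infty$ have the resulting subspace $U$ as its kernel. Then $\xi\,\iota_\psi^t\,\iota_\phi=0$, so $\xi$ vanishes in the localization.
\medskip

\textbf{Step 2.} We construct a class $\zeta\in H^0(\cA_s(\tL)\otimes_\Gamma C)$ with $N(\zeta)=1$. As each $C_k$ is free of finite rank, the formula $\xi\otimes c\mapsto\sum_g(g\cdot\xi)\otimes gc$ identifies $\cA_s(\tL)\otimes_\Gamma C$ with the complex of equivariant forms on $\tL$ with values in $\R\otimes C$. Under this identification $N$ is induced by $\varepsilon$. By the de Rham theorem, the cohomology of this complex in degree zero is the group of homotopy classes of equivariant chain maps from the singular chains of $\tL$ to $\R\otimes C$. Evaluation at time zero, followed by an equivariant equivalence from singular to simplicial chains on $\tM$, is such a map, and it preserves the augmentations. We let $\zeta$ be its class.

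By Step 1, the complex $\cA_s(\tL)_\infty\otimes_\Gamma C$ is acyclic. It is the direct limit of the complexes $\cA_s(\tL)_r\otimes_\Gamma C$. Hence there is a \emph{finite} $r$, which we now fix, such that
\begin{equation}\label{e:dies}
\zeta\longmapsto0\quad\text{in }H^0\big(\cA_s(\tL)_r\otimes_\Gamma C\big).
\end{equation}

\textbf{Step 3.} We construct a family of loops on which $\Phi_r$ can be inverted without killing the unit. The groups $H_s(\tM;\Z)$ have finite rank for $s<d$. By the Hurewicz theorem modulo the Serre class of abelian groups of finite rank, the spherical classes span a subspace of finite codimension in $H_d(\tM;\Q)$. So there are pointed maps $f_1,\dots,f_r:S^d\to\tM$ whose classes $x_1,\dots,x_r\in H_d(\tM;\Q)\subset H$ are linearly independent. Define
\[
Z:=(\Omega S^d)^r,\qquad f:=\mu\circ(\Omega f_1\times\dots\times\Omega f_r):Z\longrightarrow\Omega\subset\tL .
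\]
Since $d$ is odd, $H^*(Z;\R)=\R[u_1,\dots,u_r]$, where $u_k$ is a generator of degree $q$ coming from the $k$-th factor. By \eqref{e:prim}, for a suitable normalization of the $u_k$,
\[
f^*\iota_\phi=\phi(x_1)u_1+\dots+\phi(x_r)u_r .
\]
If $\phi\in\Phi_r$, its kernel cannot contain all the $x_k$, and so $f^*\iota_\phi\neq0$. A polynomial ring is an integral domain. Regarding $\cA(Z)$ as an $\cA(\tL)$-module through $f$, we conclude that
\begin{equation}\label{e:survives}
1\neq0\quad\text{in }H^0\big(\cA(Z)_r\big).
\end{equation}

\textbf{Step 4.} We show that \eqref{e:dies} and \eqref{e:survives} are incompatible. Consider $X:=\Gamma\times Z$ with the equivariant map $X\to\tL$, $(g,y)\mapsto g\cdot f(y)$, and the subcomplex
\[
\cD:=\bigoplus_{g\in\Gamma}\cA(\{g\}\times Z)\ \subset\ \cA_s(X).
\]
It is invariant under $\Gamma$ and under multiplication by $\cA(\tL)$. In cohomology the inclusion induces the natural map $H^*(Z;\R)\otimes_\R\R\Gamma\to H^*(Z;\R\Gamma)$, which is an isomorphism because $Z$ has finite Betti numbers. Therefore the two maps
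\[
\cD\otimes_\Gamma C\longrightarrow\cA_s(X)\otimes_\Gamma C,\qquad \cD_r\otimes_\Gamma C\longrightarrow\cA_s(X)_r\otimes_\Gamma C
\]
are quasi-isomorphisms. Let $\zeta'\in H^0(\cD\otimes_\Gamma C)$ correspond to the pull-back of $\zeta$ to $X$. By the naturality of $N$ we have $N(\zeta')=1\in H^0(Z;\R)$, and by \eqref{e:dies} the image of $\zeta'$ in $H^0(\cD_r\otimes_\Gamma C)$ is zero.

The group $\Gamma$ permutes the summands of $\cD$, and those of $\cD_r$, freely and transitively. Hence
\[
\cD\otimes_\Gamma C=\cA(Z)\otimes C,\qquad \cD_r\otimes_\Gamma C=\cA(Z)_r\otimes C,
\]
and on the first of these complexes $N$ is the map $\operatorname{id}\otimes\varepsilon$. This map is defined on the second complex as well, and it commutes with the localization. It follows that the image of $1=N(\zeta')$ in $H^0(\cA(Z)_r)$ is zero, contrary to \eqref{e:survives}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{p:main}]
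If the statement fails, it fails over a prime field, and we are in the setting of Section \ref{s:trans}. If $K=\F_p$ or $q$ is odd, then Lemma \ref{l:nilp} and Proposition \ref{p:nil} contradict Lemma \ref{l:products}. The other case is excluded by Proposition \ref{p:loc}.
\end{proof}

\section{The duality lemma and the proof of the main results}\label{s:proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Since $\tM$ is homologically infinite, \textbf{(F)} fails by Proposition \ref{p:main}. By Lemma \ref{l:finite}, any $4n$ consecutive sufficiently large integers contain an escaping index. The conclusion follows from Lemma \ref{l:distinct}.
\end{proof}

The two corollaries rest on a variant of the classical fact that Poincar\'e duality passes from the total space of a fibration to its base and fiber, cf.\ \cite{Got79}. We include the proof, since we make no finiteness assumption on the classifying space of $\Gamma$.

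\begin{lemma}\label{l:duality}
Let $K$ be a field such that $H_*(\tM;K)$ is finite-dimensional, and let $m$ be the largest integer with $H_m(\tM;K)\neq0$. Then $H^*(\Gamma;K\Gamma)$ is one-dimensional and concentrated in degree $n-m$.
\end{lemma}

\begin{proof}
Let $C=C_*(\tM;K)$ and $C^\vee:=\Hom_K(C,K)$. As $C$ is a bounded complex of free modules, $H^*(M;K\Gamma)$ is the hypercohomology of $\Gamma$ with coefficients in $\Hom_K(C,K\Gamma)$. The natural equivariant map $C^\vee\otimes K\Gamma\to\Hom_K(C,K\Gamma)$ is a quasi-isomorphism, because $C$ has finite-dimensional homology. The map $c\otimes g\mapsto g^{-1}c\otimes g$ identifies $C^\vee\otimes K\Gamma$ with the same complex in which $\Gamma$ acts only on the second factor. As a complex of vector spaces, $C^\vee$ is homotopy equivalent to its cohomology. We obtain an isomorphism of graded vector spaces
\[
H^*(M;K\Gamma)\cong H^*(\tM;K)\otimes H^*(\Gamma;K\Gamma).
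\]
On the other hand, Poincar\'e duality on the orientable manifold $\tM$ gives
\[
H^i(M;K\Gamma)\cong H^i_c(\tM;K)\cong H_{n-i}(\tM;K).
\]
Comparing total dimensions we find $\dim H^*(\Gamma;K\Gamma)=1$. Comparing the lowest non-vanishing degrees we see that it sits in degree $n-m$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:group}]
By Lemma \ref{l:duality}, $H_*(\tM;K)$ is infinite-dimensional. Hence Theorem \ref{thm:main} applies.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:four}]
If $\Gamma$ is finite and the metric is Riemannian, the statement is proved in \cite{Wan26,CDZ26}. Let $\Gamma$ be infinite, and suppose that some Finsler metric on $M$ has only finitely many geometrically distinct closed geodesics. The same is then true for its lift to any finite cover.

By Theorem \ref{thm:main}, $H_*(\tM;K)$ is finite-dimensional for every field $K$. The manifold $\tM$ is simply connected and not contractible, so its reduced integral homology is non-zero. Hence its reduced homology over some prime field $K$ is non-zero. Since $\tM$ is not compact, the integer $m$ of Lemma \ref{l:duality} equals $2$ or $3$.

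If $m=3$, then $\dim H^1(\Gamma;K\Gamma)=1$. Thus $\Gamma$ has two ends, and a finite cover of $M$ has fundamental group $\Z$. Every Finsler metric on a closed manifold of dimension at least two with this fundamental group has infinitely many geometrically distinct closed geodesics \cite{BH84,BJ11}, which is a contradiction.

If $m=2$, then $\dim H^2(\Gamma;K\Gamma)=1$. By a theorem of Bowditch \cite{Bow04}, a finitely presented group with this property, for some field $K$, contains the fundamental group of a closed orientable surface of positive genus as a subgroup of finite index. So a finite cover of $M$ has first Betti number at least two. On this cover, the shortest loops in pairwise non-proportional rational homology classes give infinitely many geometrically distinct closed geodesics. This is again a contradiction, and the corollary is proved.
\end{proof}

\end{document}
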